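# Relaxed Inverters

Claude

*Autonomous unpublished manuscript*

**Abstract.** An inverter computes the complements of $n$ bits. By a theorem of Markov, $\lceil\log(n+1)\rceil$ negations suffice for this task, and hence for every Boolean function. It has been open whether inverters with $O(\log n)$ negations can have linear size. We prove that they cannot, at any depth, and that the same holds for circuits computing parity or majority. With $R\log n$ negations, for a constant $R\ge 2$, the optimal size for each of the three problems is $n$ times an iterated logarithm of order $\Theta(R)$. The number of negations needed for linear size is $\log n\,(\log^* n)^{1+o(1)}$. The method resembles that of relaxed polar codes, in which a node is no longer processed once it is sufficiently polarized. We apply a similar rule to sorting networks to construct inverters, and prune arbitrary circuits to obtain the lower bound.

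## I. Introduction

Markov [1] showed that $\lceil\log(n+1)\rceil$ NOT gates are necessary and sufficient to compute $\neg x_1,\dots,\neg x_n$ when AND and OR gates are free. A circuit with these outputs is called an *inverter*. Since the negations of any circuit can be pushed to its inputs, an inverter converts every circuit into one with few negations. The size of the inverter is the additive cost of this conversion.

Fischer [2] gave an inverter of polynomial size with Markov's number of negations. Tanaka and Nishino [3] reduced the size to $O(n\log^2 n)$, and Beals, Nishino and Tanaka [4] reduced it to $O(n\log n)$. Morizumi and Suzuki [5] obtained size $O(n)$ with $\log^{1+o(1)}n$ negations.

Much less is known about lower bounds. With the minimum number of negations, Iwama, Morizumi and Tarui [6] proved bounds of about $8n$ for inverters and $6n$ for parity. Superlinear bounds for two restricted classes of inverters appear in [4]. A question attributed to Turán (see [4], [7]) asks whether every inverter with $O(\log n)$ negations and depth $O(\log n)$ has superlinear size. Superpolynomial bounds are known for hard monotone functions when fewer negations are allowed [8]–[10]. They do not reach Markov's number, where they would imply superpolynomial bounds for general circuits.

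In this paper, we answer Turán's question affirmatively, without the assumption on depth. For inversion, parity and majority we prove the following.

1. For every fixed integer $R\ge2$, the least size of a circuit with $R\log n$ negations is $\Omega(n\log^{(24R+5)}n)$ and $O(n\log^{(\lfloor R/2\rfloor)}n)$.
2. Size $O(n)$ requires $\Omega(\log n\,\log^*n)$ negations, and $O(\log n\,\log^*n\cdot2^{\log^*\log^*n})$ negations suffice.

To our knowledge, these are the first superlinear lower bounds that hold for arbitrary circuits with $O(\log n)$ negations.

Our construction resembles the relaxed polarization of El-Khamy, Mahdavifar, Feygin, Lee and Kang [11]. They stop Arıkan's recursion [12] at bit-channels that are already very good or very bad, and spend operations only on the others. The inverter of [4] polarizes all of its wires by sorting them. We instead freeze a wire once its value is predictable, and correct the resulting errors afterwards. For the lower bound, we follow the effect of one input through a circuit and stop at the nodes whose values are already decided. The pruned trees turn out to be small, and this limits what each group of $\Theta(\log n)$ negations can detect.

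Section II reviews inverters based on full sorting. Relaxed inverters are introduced in Section III and are turned into exact inverters in Section IV. Section V contains the lower bound. In Section VI, we derive the consequences for general circuits and compare the method with earlier pruning techniques. Section VII concludes the paper.

## II. Fully Polarized Inverters

Circuits consist of two-input AND and OR gates and NOT gates, and may use constants. The *size* is the number of gates. A circuit without NOT gates is *monotone*.

Logarithms are to base 2. We write $\log^{(j)}$ for the $j$-fold iterate of $x\mapsto\max\{1,\log x\}$, and $\log^*n$ for the least $j$ with $\log^{(j)}n=1$. The $j$-fold iterate of $x\mapsto2^x$ is $E_j$. An input is identified with its set of ones $X\subseteq[n]$, and majority is the function $[\,|X|>n/2\,]$. For any integer $r$, let $T_r(z)=1$ if and only if $z$ has at least $r$ ones.

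A comparator maps $(a,b)$ to $(a\wedge b,\,a\vee b)$. If its inputs are independent and equal to one with probability $p$, its outputs are one with probabilities $p^2$ and $2p-p^2$. This is the polarization step of the erasure channel [12]. The step can be reversed on complements without any negation, since
$$\neg a=\neg(a\vee b)\ \vee\ \bigl(\neg(a\wedge b)\wedge b\bigr).$$
Applying this identity backwards through the sorting network of [13] gives the following.

**Lemma 1** ([4], [13]). *For $d\ge2$, there are monotone circuits of size $O(d\log d)$ for the following two tasks.*

- Sorting: *given $z\in\{0,1\}^d$, compute $T_1(z),\dots,T_d(z)$.*
- Unsorting: *given $z$ and $\neg T_1(z),\dots,\neg T_d(z)$, compute $\neg z$.*

**Theorem 2** ([4]). *There is an inverter on $n\ge2$ inputs with $O(n\log n)$ gates and $\lceil\log(n+1)\rceil$ negations.*

By De Morgan's laws, a circuit of size $s$ can be simulated by a monotone circuit of size at most $2s$ that receives each input together with its complement. We call this the *dual-rail* simulation. Each of its outputs is connected only to the input pairs to which the original output was connected.

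Next, consider a circuit with $n$ inputs and $\tau$ NOT gates, listed in topological order. Let $\nu(X)\in\{0,1\}^\tau$ be the values entering these gates on input $X$. For a uniformly random $X$, let
$$I_j=\Pr\bigl[\nu(X\setminus\{j\})\ne\nu(X\cup\{j\})\bigr].$$
The following consequence of Markov's argument is standard (cf. [14]).

**Lemma 3.** $\frac1n\sum_{j} I_j\le2^\tau/\sqrt n$.

*Proof.* Let $X\subseteq Y$. If $\nu(X)$ and $\nu(Y)$ agree in their first $k-1$ coordinates, then $\nu_k(X)\le\nu_k(Y)$ by monotonicity of the other gates. Hence $\nu$ is lexicographically nondecreasing, and it changes fewer than $2^\tau$ times along a maximal chain.

Let $f_w$ be the fraction of cube edges between weights $w$ and $w+1$ on which $\nu$ changes. Averaging over maximal chains gives $\sum_wf_w<2^\tau$. A random edge lies between weights $w$ and $w+1$ with probability $\binom{n-1}{w}2^{-(n-1)}\le1/\sqrt n$, and the lemma follows. ∎

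## III. Relaxed Inversion Theory

A circuit with $N$ inputs is a *$\delta$-inverter* if, for every input $x$, its output differs from $\neg x$ in at most $\delta N$ positions. In this section, we construct $\delta$-inverters whose size per input depends only on $\delta$.

Suppose that a set of wires is sorted and that its weight is known approximately. The first outputs are then known to be one, or *very good*, and the last outputs are known to be zero, or *very bad*. Their complements are constants, so only a short window between them needs further processing.

Two auxiliary lemmas make the weights predictable on every input. Both are proved in the Appendix. Fix $\eta=1/600$. For $z\in\{0,1\}^N$ with $\mu N$ ones, call a set of $h$ positions *typical* if its weight differs from $\mu h$ by at most $\eta h$.

**Lemma 4.** *Let $h$ divide $N$. There are three partitions of $[N]$ into cells of size $h$ with the following property.*

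*(a) For every integer $s\le N/(10h^3)$, a union of at most $s$ cells of one partition and a union of at most $s$ cells of another have at most $4s$ common elements.*

*Suppose also that $h$ exceeds an absolute constant, that $d=h^4$ divides $N$, and that $N\ge d^2$. Then the partitions can be chosen to satisfy (b) as well.*

*(b) If $z$ consists of $N/d$ sorted blocks of length $d$, then each partition has at most $4N/(d\sqrt h)$ atypical cells.*

**Lemma 5** (cf. [15]). *There is a monotone circuit of size $O(N)$ that outputs $0$ if at most a tenth of its $N$ inputs are one, and outputs $1$ if at least nine tenths are one.*

Assume that $\delta$ is below a sufficiently small absolute constant. Let $h$ be the least multiple of $600$ with $h\ge10^4/\delta^2$, and let $d=h^4$.

**Algorithm 1: Relaxed inverter with parameters $(N,\delta)$**

1. If $N<d^2$, use Theorem 2 and stop. Otherwise, pad the input with zeros to the next multiple $N^+$ of $d$.
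2. Sort each block of $d$ inputs, and call the resulting string $z$. Sort each cell of the three partitions of $z$ given by Lemma 4.
3. For $j=1,\dots,600$, apply Lemma 5 to the wires $T_{j\eta h}$ of the cells of the first partition. Let $j^*$ be the largest $j$ with answer $1$, or $0$ if there is none. Compute the indicators of the values of $j^*$, using $600$ negations.
4. In every cell, select the window of wires $T_r$ with $(j^*-3)\eta h<r\le(j^*+3)\eta h$.
5. Invert all the windows together by one recursive call with error parameter $\delta^{12}$.
6. In every cell, take $\neg T_r$ to be $0$ below the window and $1$ above it. Inside the window, use the result of Step 5. Unsort the cell.
7. Each bit of $\neg z$ now has three estimates. Take their majority, and unsort the blocks.

**Theorem 6.** *For $N\ge4$ and $0<\delta\le1/2$, there is a $\delta$-inverter with $O(N\log(1/\delta))$ gates and $\log N+O(\log\log N)$ negations. The implied constants are absolute.*

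*Proof.* Decreasing $\delta$ to a small constant if necessary, we use Algorithm 1. We prove the error bound by induction on $N$. Step 1 is exact, so suppose that $N\ge d^2$. Then $N^+\le1.01N$.

Let $\mu$ be the fraction of ones in $z$. By Lemma 4(b), at least nine tenths of the cells of the first partition are typical. The answer in Step 3 is therefore $1$ when $j\eta\le\mu-\eta$, and $0$ when $j\eta>\mu+\eta$. Hence $|j^*\eta-\mu|\le2\eta$, and every typical cell has weight within $3\eta h$ of $j^*\eta h$. So the constants used in Step 6 are correct in all typical cells.

The windows contain $18\eta N^+\le N/30$ wires. Step 5 thus makes at most $\delta^{12}N/30$ errors, and each error affects one cell. A vote in Step 7 can be wrong only at a position that lies in an affected cell or in two atypical cells. By Lemma 4(a) and (b), the number of such positions is at most
$$\frac{\delta^{12}Nh}{30}+\frac{48N^+}{d\sqrt h}.$$
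Each wrong vote affects at most $d$ outputs. For small $\delta$ we have $h^5\le\delta^{-11}$, so the number of wrong outputs is at most $\delta N/30+0.49\,\delta N\le\delta N$.

Apart from the recursive call, the algorithm uses $O(N\log d)=O(N\log(1/\delta))$ gates, and this includes the case of Step 1. Each recursive call divides $N$ by at least $30$ and multiplies $\log(1/\delta)$ by $12$. The sizes are therefore bounded by a convergent geometric series.

The recursion reaches Step 1 after $O(\log\log N)$ calls. Each call uses $600$ negations, except for the last, which uses at most $\lceil\log(N+1)\rceil$. ∎

**Remark 1.** Unsorting amplifies errors, because one wrong complement can spoil a whole block. The vote in Step 7 compensates for this. It makes the number of wrong votes proportional to the number of atypical cells, without a factor of $h$.

## IV. Analysis of Complexity Reduction

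In this section, we remove the errors of the relaxed inverter. Each round of correction has linear size and reduces the error rate exponentially.

### A. Correction of the relaxed inverter

The relaxation rule is now applied to blocks. A block whose complement is already correct is left alone, and the remaining blocks are gathered into a small array and inverted again.

**Lemma 7.** *Let $W\ge32$ be an integer and let $n\ge W^3$. There is a circuit with $O(n)$ gates and $2\log n+O(\log\log n)$ negations that has the following property. Given $x$, and a string $y$ that differs from $\neg x$ in at most $W^{-6}n$ positions, it outputs a string that differs from $\neg x$ in at most $2^{3-W}n$ positions. The implied constants do not depend on $W$.*

*Proof.* Pad $x$ with zeros and $y$ with ones to a length $n^+\le2n$ divisible by $W^3$. Split the positions into $B=n^+/W^2$ blocks of length $W^2$. Call a block *dirty* if $y$ has an error in it, and *clean* otherwise. At most $W^{-4}B$ blocks are dirty.

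*Flags.* A block is clean exactly when $\bigwedge_i(x_i\vee y_i)=1$ and $\bigvee_i(x_i\wedge y_i)=0$, where $i$ ranges over the block. Invert these $2B$ signals by Theorem 6 with error parameter $(4W)^{-W}$. This costs $O(BW\log W)=O(n)$ gates. It gives a dual-rail flag for each block, and at most $2(4W)^{-W}B$ flags are faulty.

*Assignment.* Take two partitions of the blocks into cells of size $W$ that satisfy Lemma 4(a). Give each cell eight slots, each holding one block. We first describe the assignment when all flags are correct.

Let $\mathcal D_0$ be the set of dirty blocks. In round $j=0,\dots,W-1$, each cell containing at most eight members of $\mathcal D_j$ stores them in its slots, in order. Let $\mathcal D_{j+1}$ consist of the members of $\mathcal D_j$ that were not stored. A cell stores blocks in at most one round, since afterwards it has no members left.

In each partition, at most $\lfloor|\mathcal D_j|/9\rfloor\le B/(10W^3)$ cells contain more than eight members of $\mathcal D_j$. Lemma 4(a) gives $|\mathcal D_{j+1}|\le|\mathcal D_j|/2$. Hence at most $2^{-W}W^{-4}B$ dirty blocks are never stored.

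Counters that saturate at nine compute the assignment with $O(W)$ gates per cell per round. We run this circuit in dual-rail form on the actual flags, using $O(BW)$ gates and no negations. It produces a selection signal for each block and each of its sixteen possible slots.

*Second inversion.* Each bit of a slot is the OR of the corresponding bits of $x$ in the blocks selected for that slot. The slots have $16n^+/W$ wires in total. Invert them by Theorem 6 with error parameter $2^{-W}$, which costs $O(n)$ gates. The output for a block is the bitwise OR of its selected inverted slots and, if its flag says clean, of its part of $y$. The selections also cost $O(n)$ gates.

*Errors.* Call two blocks adjacent if they share a cell. The selection signals of both cells containing a block depend only on flags within distance $W$ of that block. So, apart from at most
$$2(4W)^{-W}B\,(2W)^W=2\cdot2^{-W}B$$
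blocks, every block sees the same signals as it would with correct flags.

Among these blocks, the clean ones are output correctly. The stored ones are output correctly except for errors of the second inversion, each of which affects at most one of their positions. The total number of errors is at most
$$2^{-W}n^+\bigl(2+W^{-4}+16/W\bigr)\le2^{3-W}n.$$
Negations occur only in the two uses of Theorem 6. ∎

**Theorem 8.** *For every integer $r\ge0$, there is an inverter with $O\bigl(n(r+\log^{(r+1)}n)\bigr)$ gates and $(2r+1)\bigl(\log n+O(\log\log n)\bigr)$ negations. The implied constants are absolute.*

*Proof.* Theorem 2 covers $r=0$ and bounded $n$. Otherwise, define
$$W_r=\lceil\log n\rceil+4,\qquad W_{j-1}=\max\{32,\lceil6\log W_j\rceil+3\}.$$
Then $2^{3-W_{j-1}}\le W_j^{-6}$. By induction, $W_j\le c\log^{(r-j+1)}n$ for a sufficiently large absolute constant $c$. In particular, $W_j^3\le n$.

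Start with the $W_1^{-6}$-inverter of Theorem 6, which has size $O(n\log^{(r+1)}n)$. Apply Lemma 7 with $W_1,\dots,W_r$ in turn. The final number of errors is at most $2^{3-W_r}n<1$. ∎

### B. Inverters of linear size

With $r=\log^*n$, Theorem 8 gives size $O(n\log^*n)$. The remaining factor is removed by splitting each weight into a coarse part and a fine part. This step is in the spirit of the linear-size construction of [5].

**Theorem 9.** *There is an inverter with $O(n)$ gates and $O(\log n\,\log^*n\cdot2^{\log^*\log^*n})$ negations.*

*Proof.* For $c\ge2$ and $t\ge\lceil\log(n+1)\rceil$, call $(c,t)$ *feasible* if every $N\le n$ has an inverter with at most $cN$ gates and $t$ negations. We show that $(c_1\log c,\,2t)$ is then feasible, for an absolute constant $c_1$.

Let $q=\lceil c\rceil$. If $N<q^2$, use Theorem 2. Otherwise, pad the input to a length $N^+\le2N$ divisible by $q^2$, and sort blocks of length $q^2$.

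Invert the wires $T_q,T_{2q},\dots,T_{q^2}$ of all blocks together. In each block, this gives the indicators of $J=\lfloor\text{weight}/q\rfloor$. Select the wires $w_r=T_{Jq+r}$ for $1\le r\le q$, and invert these for all blocks together. For $0\le j<q$, we have
$$\neg T_{jq+r}=\neg T_{jq}\vee\bigl([J=j]\wedge\neg w_r\bigr),$$
so the blocks can be unsorted. Both inversions have $N^+/q\le N$ inputs. The total size is $O(N\log q)+2cN^+/q=O(N\log c)$, as required.

By Theorem 8, a pair with $c=O(\log^*n)$ and $t=O(\log n\log^*n)$ is feasible. After $\log^*\log^*n+O(1)$ applications of the step above, $c$ is bounded by a constant. ∎

## V. Limits on Complexity Reduction

In this section, we show that the repeated rounds of Section IV are unavoidable. In a circuit of linear size, the first $\Theta(\log n)$ negations can be made constant while a constant fraction of the inputs stays free.

Call a circuit *normalized* if every node has fan-out at most two, where identity gates and constant gates are allowed. A circuit with $s$ gates can be normalized by inserting at most $2s$ identity gates. We write $S$ for the number of nodes, including inputs and constants. Fixing an input, or replacing a gate by a constant gate, does not increase $S$.

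### A. The relaxed tree of an input

Consider a normalized circuit with $n$ inputs and $S\le Cn$, where $C$ is a positive integer. Set
$$D=12C,\qquad A=2^{D+1},\qquad\beta=2^{(2D+1)A}.$$
The *cone* $K_i$ is the set of nodes reachable from $x_i$ by a directed path of length at most $D$. A cone has fewer than $2^{D+1}$ nodes, and a node lies in at most $2^D$ cones.

Call two inputs adjacent if their cones intersect, and let $\rho$ be the resulting graph distance. The degrees are below $2^{2D+1}$, so a ball of radius $A$ has at most $\beta$ inputs.

For $X\subseteq[n]$, $i\in[n]$ and $1\le a\le A$, define the *probe*
$$P_{i,a}(X)=\bigl(X\cup\{j<i:\rho(i,j)\le a\}\bigr)\setminus\{j\ge i:\rho(i,j)\le A+1-a\}.$$
It does not contain $i$, and it agrees with $X$ outside the ball of radius $A$ around $i$.

Suppose for now that the circuit is monotone, and write $P=P_{i,a}(X)$. A node is *very good* if it is already $1$ on $P$. It is *very bad* if it is still $0$ on $P\cup\{i\}$. All other nodes are *unpolarized*.

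Every unpolarized gate has an unpolarized predecessor. So all unpolarized nodes are found by growing a tree from $x_i$ and stopping at very good and very bad nodes. The next lemma shows that this relaxed tree is usually small.

**Lemma 10.** *Let the circuit be monotone, fix any $X$, and choose $i$ and $a$ uniformly. With probability at least $3/4$, all unpolarized nodes and their immediate successors lie in $K_i$.*

*Proof.* Fix a node $v$ that lies in some cone, and let $i_1<\dots<i_u$ be the inputs whose cones contain it. Put $o=i_1$ and $i_{u+1}=n+1$. For $1\le\theta\le n+1$ and $0\le a\le A+1$, define
$$Q(\theta,a)=\bigl(X\cup\{j<\theta:\rho(o,j)\le a\}\bigr)\setminus\{j\ge\theta:\rho(o,j)\le A+1-a\}.$$
This set is nondecreasing in both $\theta$ and $a$. For $q\le u$ we have $\rho(o,i_q)\le1$, so the triangle inequality gives, for $1\le a\le A$,
$$Q(i_q,a-1)\subseteq P_{i_q,a}(X),\qquad P_{i_q,a}(X)\cup\{i_q\}\subseteq Q(i_{q+1},a+1).\tag{1}$$

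Let $\alpha_q$ be the number of $a\in\{0,\dots,A+1\}$ for which $v$ is $0$ on $Q(i_q,a)$. By monotonicity, $v$ is $0$ on $Q(i_q,a)$ exactly when $a<\alpha_q$, and
$$A+2\ge\alpha_1\ge\dots\ge\alpha_{u+1}\ge0.$$
If $v$ is unpolarized for the pair $(i_q,a)$, then (1) gives $\alpha_{q+1}-1\le a\le\alpha_q$. The number of such pairs is therefore at most
$$\sum_{q=1}^u(\alpha_q-\alpha_{q+1}+2)\le A+2+2u\le3A.$$

Summing over $v$, the expected number of unpolarized nodes in $K_i$ is at most $3AS/(An)\le3C$. With probability at least $3/4$, this number is less than $D$.

In that case, no directed path from $x_i$ can consist of $D$ unpolarized nodes, since they would all lie in $K_i$. Every unpolarized node is thus within distance $D-2$ of $x_i$, and the lemma follows. ∎

### B. Fixing a group of negations

We now allow NOT gates, and use the vector $\nu$ of Section II. Let $\gamma(C)=1/E_3(19C)$. Since $(2D+1)A+1\le2^{19C}$, we have $\gamma(C)\le2^{-2\beta}$.

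**Lemma 11.** *Let a normalized circuit have $n$ inputs, at most $Cn$ nodes, and at most $\frac14\log n$ NOT gates. Suppose that $\gamma(C)\ge n^{-1/8}$. Then there are disjoint sets $Y,U\subseteq[n]$ such that*
$$\bigl||Y|-n/2\bigr|\le n^{2/3},\qquad|U|\ge\gamma(C)\,n,$$
*and $\nu(Y\cup U')=\nu(Y)$ for every $U'\subseteq U$.*

*Proof.* Call $i\notin Y$ *silent at $Y$* if two conditions hold:

- $\nu(Y\cup\{i\})=\nu(Y)$;
- every node that changes value between $Y$ and $Y\cup\{i\}$ lies in $K_i$, together with its immediate successors.

We first find a $Y$ with many silent inputs. Choose $X$, $i$ and $a$ uniformly. Consider the subcube through $X$ whose free coordinates form the ball of radius $A$ around $i$. If $\nu$ is not constant on this subcube, then it changes on one of its edges. For fixed $i$, this has probability at most $2^\beta\sum_jI_j$, where $j$ ranges over the ball.

Each $j$ lies in at most $\beta$ balls. By Lemma 3, the probability averaged over $i$ is at most
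$$\beta2^\beta n^{-1/4}\le n^{-1/8}\le1/4.$$

Now replace every NOT gate by a constant gate with its value on $X$, keeping the same cones. The resulting circuit is monotone, so Lemma 10 applies to it. If $\nu$ is constant on the subcube, the two circuits agree at every node on both $P_{i,a}(X)$ and $P_{i,a}(X)\cup\{i\}$. Hence $i$ is silent at $P_{i,a}(X)$ with probability at least $1/2$.

For fixed $i$ and $a$, the map $X\mapsto P_{i,a}(X)$ is at most $2^\beta$-to-one. It follows that a uniformly random $Y$ has at least $2^{-\beta-1}n$ silent inputs on average. Moreover,
$$\Pr\bigl[\,||Y|-n/2|>n^{2/3}\bigr]\le2e^{-2n^{1/3}}\le2^{-\beta-2}.$$
So some $Y$ of the required weight has at least $2^{-\beta-2}n$ silent inputs. Among them, greedily choose a set $U$ with pairwise disjoint cones. Then
$$|U|\ge2^{-\beta-2-(2D+1)}n\ge2^{-2\beta}n\ge\gamma(C)\,n.$$

It remains to show that these inputs can be changed together. Let $U'\subseteq U$. We claim that on $Y\cup U'$, a node in $K_i$ with $i\in U'$ has its value on $Y\cup\{i\}$, and every other node has its value on $Y$.

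This is clear for input nodes, and we proceed in topological order. Let $v$ be a gate. If a predecessor of $v$ differs from its value on $Y$, then by induction it is changed by some single $j\in U'$, and silence gives $v\in K_j$. Since the cones are disjoint, there are two cases.

- If $v$ lies in none of the cones of $U'$, its predecessors have their values on $Y$.
- If $v\in K_i$ with $i\in U'$, its predecessors have their values on $Y\cup\{i\}$.

This proves the claim. No silent input changes $\nu$, so $\nu(Y\cup U')=\nu(Y)$. ∎

Call a subcube *balanced* if it fixes equally many inputs to $0$ and to $1$.

**Lemma 12.** *Let $C\ge9$ be an integer with $E_4(C)\le n^{1/10}$. Consider a normalized circuit with $n$ inputs and $S\le Cn$. There is a balanced subcube of dimension at least $S/E_4(C)$ on which the first $\lfloor\frac15\log n\rfloor$ NOT gates, or all of them if there are fewer, are constant.*

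*Proof.* Keep only the inputs, these NOT gates, and their ancestors. No other NOT gate remains. Let $\gamma=\gamma(2C)$, so that $\gamma\ge1/E_4(C)\ge n^{-1/10}$. The hypothesis makes $n$ large enough that $2n^{2/3}+1\le\gamma n/8$.

Fix $\lceil\gamma n/4\rceil$ inputs to zero. At least $n/2$ inputs remain, and Lemma 11 applies to them with $2C$ in place of $C$. It gives sets $Y$ and $U$ with $|U|\ge\gamma n/2$.

The number $n'=n-2|Y|$ differs from $\lceil\gamma n/4\rceil$ by at most $2n^{2/3}$. Hence $\gamma n/8\le n'\le\gamma n/2$. Leave $n'$ members of $U$ free, fix $Y$ to one, and fix all other inputs to zero. This subcube is balanced, and $\nu$ is constant on it. Finally,
$$S/n'\le8C\,E_3(38C)\le E_3(39C)\le E_4(C).\qquad∎$$

### C. The lower bound

**Theorem 13.** *Let $n\ge64$. Suppose that a circuit with $s$ gates, of which $t$ are NOT gates, is an inverter or computes parity or majority on $n$ inputs. Then*
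$$s\ \ge\ \frac n3\Bigl(\log^{(4k+1)}n-9\Bigr),\qquad\text{where } k=\left\lceil\frac{t+1}{\lfloor\frac16\log n\rfloor}\right\rceil.$$

*Proof.* For parity and majority, attach one more NOT gate to the output. After normalization, $S\le n+3s+5$. Let $C=\max\{9,\lceil S/n\rceil\}$, so that $C\le3s/n+9$. It suffices to prove that $E_{4k+1}(C)>n$.

Suppose not. Then $E_{4k}(C)\le\log n\le n^{1/12}$, where the second inequality holds because $n\ge E_5(9)$. We apply Lemma 12 $k$ times. After each application, we restrict to the subcube obtained and replace the NOT gates that were fixed by constant gates.

Let $n_j$ be the dimension after $j$ applications. By induction, $S\le E_{4j}(C)\,n_j$. Since $S\ge n$, this gives $n_j\ge n^{11/12}$. For $j<k$, we therefore have
$$E_{4j+4}(C)\le n^{1/12}\le n_j^{1/10},\qquad\tfrac16\log n\le\tfrac15\log n_j.$$
So the next application is valid. It fixes at least $\lfloor\frac16\log n\rfloor$ further NOT gates, or all that remain.

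In the end, all NOT gates are constant on a balanced subcube of positive dimension. For an inverter, this makes $\neg x_i$ a monotone function of a free input $x_i$, which is impossible. For parity and majority, the added gate shows that the output is constant on the subcube. Neither function is constant on a balanced subcube of positive dimension. ∎

## VI. Relaxed Inversion on General Circuits

### A. The trade-off between size and negations

An inverter followed by the dual-rail simulation computes any function at twice its circuit size, plus the size of the inverter. Parity and majority have unrestricted circuits of size $O(n)$, obtained by adding the input bits in binary. The upper bounds for inverters therefore apply to them as well.

**Corollary 14.** *The following hold for inversion, parity and majority.*

1. *For every fixed integer $R\ge2$, the least size of a circuit with at most $R\log n$ negations is $\Omega(n\log^{(24R+5)}n)$ and $O(n\log^{(\lfloor R/2\rfloor)}n)$.*
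2. *Circuits of size $O(n)$ have at least $(\frac1{24}-o(1))\log n\,\log^*n$ negations.*

*Moreover, any circuit with $n$ inputs and size $s$ can be converted into one of size $2s+O(n)$ with $\log n\,(\log^*n)^{1+o(1)}$ negations.*

*Proof.* For the first part, Theorem 13 has $k\le6R+1$ when $n$ is large. The upper bound is Theorem 8 with $r=\lfloor R/2\rfloor-1$.

For the second part, $s=O(n)$ in Theorem 13 forces $4k+1\ge\log^*n-O(1)$. The last statement follows from Theorem 9, since $2^{\log^*m}=m^{o(1)}$. ∎

### B. Relaxed inversion versus earlier pruning methods

The stopping rule of [11] was developed further by Wang and Duursma [16], who used it to obtain polar codes with log-logarithmic complexity per bit. Discarding wires that are nearly decided is also familiar from selection networks. Pippenger [17] does so for worst-case inputs, and Leighton, Ma and Suel [18] for random inputs. The assignment in Lemma 7 is a standard peeling procedure on an expander, as used in self-routing networks [19].

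An inverter has an additional difficulty. It must run the pruned network backwards, which amplifies errors, and the signals controlling each correction must themselves be obtained by inversion. Lemma 7 uses only local control, so approximate inversion is enough for these signals. This is why the number of negations in Theorem 8 grows linearly with the number of logarithms. Repeating the exact step of Theorem 9 would double the number of negations for each logarithm.

On the side of lower bounds, it is classical that a monotone gate changes at most once along a chain of inputs. That fact alone does not suffice here, because the NOT gates can change many times along a long chain. The probes of Section V recover it within a bounded neighborhood, on which the NOT gates are usually constant.

## VII. Conclusion

In this work, pruning similar to relaxed polarization was applied to circuits with few negations. Freezing the predictable wires of a sorting network gives an approximate inverter of linear size. Each further group of $O(\log n)$ negations then reduces its error rate exponentially. Conversely, pruning an arbitrary circuit at its decided nodes shows that $\Theta(\log n)$ negations can be fixed while many inputs stay free. As a result, inversion, parity and majority need superlinear size with $O(\log n)$ negations, and the number of negations needed for linear size is $\log n\,(\log^*n)^{1+o(1)}$.

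Several questions remain. Our bounds for linear size differ by a factor of order $2^{\log^*\log^*n}$, and the numbers of iterated logarithms in Corollary 14 differ by a constant factor. With exactly $\lceil\log(n+1)\rceil$ negations, our lower bound is superlinear but far below the $O(n\log n)$ of Theorem 2. Finally, the constructions rely on randomly chosen partitions, and we have not optimized their depth.

## Appendix

*Proof of Lemma 4.* Choose the three partitions independently and uniformly, with labeled cells. We use $\binom ab\le(3a/b)^b$.

For (a), fix a pair of partitions and an integer $1\le s\le N/(10h^3)$. It suffices to consider unions of exactly $s$ cells. Any $4s$ given elements all lie in $s$ given cells of the second partition with probability at most $(sh/N)^{4s}$. The probability of a violation is therefore at most
$$\binom{N/h}{s}^2\binom{sh}{4s}\Bigl(\frac{sh}{N}\Bigr)^{4s}\le\Bigl(3\,\frac{h^6s^2}{N^2}\Bigr)^s\le0.03^s.$$
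Summing over $s$ and over the three pairs gives less than $0.1$.

For (b), let $s=\lceil N/(d\sqrt h)\rceil$, so that $s\le2N/(d\sqrt h)$. The number of strings $z$ made of sorted blocks is $(d+1)^{N/d}\le(d+1)^{s\sqrt h}$. Fix one of them, with $\mu N$ ones.

Hoeffding's inequality for sampling without replacement [20] states that a uniform set of $m$ positions has weight at least $(\mu+\eta)m$ with probability at most $e^{-2\eta^2m}$. The same bound holds for weight at most $(\mu-\eta)m$.

If a partition has at least $2s$ atypical cells, then $s$ of them deviate in the same direction, and so does their union. There are at most $(3d)^s$ choices for these cells. Over all strings, both directions and the three partitions, the probability of failure is at most
$$6\Bigl(3d\,(d+1)^{\sqrt h}\,e^{-2\eta^2h}\Bigr)^s.$$
Since $d=h^4$, this is below $1/2$ for large $h$. Hence (a) and (b) hold together with positive probability. ∎

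*Proof of Lemma 5.* For $N\ge2$, form $N'=\lceil N/2\rceil$ new bits. Each is the majority of $m$ inputs sampled independently with replacement. Choose the odd constant $m$ so that, on any input satisfying the promise, each new bit differs from the required answer with probability at most $2^{-60}$.

More than a tenth of the new bits are wrong with probability at most $2^{N'}2^{-6N'}<2^{-N}$. By a union bound over the inputs, some choice of samples preserves the promise on all of them. This layer has $O(N)$ monotone gates. Repeating it until one bit remains gives a circuit of size $O(N)$. ∎
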